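# Surface spectra of three-dimensional point-gap phases on large bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** A non-self-adjoint medium in three space dimensions can have a spectral gap that carries a nonzero winding number. Surface waves fill such a gap on every half-space, and a bounded sample of diameter $R$ is therefore expected to have of the order of $R^2$ eigenvalues in it. We prove that this form of bulk–boundary correspondence is false on an open set of elliptic systems, which contains the continuum version of the standard exceptional topological insulator. If the boundary is a smooth topological sphere, a fixed region of the gap contains no eigenvalue for any large $R$. For boundaries of higher genus, we prove a Weyl law under a transversality condition. Its density is determined by a cohomology class of the boundary and can be positive for the same medium. The proofs use exponential weights that solve a nonlinear Cauchy–Riemann equation on the boundary.

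## 1. Introduction

Waves in media with gain, loss, or nonreciprocal coupling are governed by non-self-adjoint operators. The spectrum of an unbounded medium of this kind may surround regions of the complex plane, called point gaps. These gaps carry topological invariants [5, 8], and in three dimensions the basic invariant is an integer winding number. For self-adjoint media, nonzero bulk invariants force boundary spectrum inside the gap [14]. Whether the same is true for point gaps is a central question in the theory of non-Hermitian topological phases.

Flat boundaries are well understood. Denner et al. [3] showed that the point gap of a slab is covered by surface waves if the winding number is nonzero, and they named such media exceptional topological insulators; see also [7]. For special orientations or symmetries the surface band collapses [3, 12]. This collapse is regarded as fine-tuned, because small perturbations restore the band. Nakamura, Bessho, and Sato [12] account for it by using invariants that depend on the orientation of the slab.

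Much less is known for samples that are bounded in all directions. The number of boundary states produced by the winding number is expected to scale with the area of the boundary; see [13] for a recent statement. On the other hand, surface waves were seen numerically to pile up at hinges [3], and it has been argued that eigenvalues of finite systems are too fragile to detect topology [6, 17]. This leaves open whether the correspondence holds for *generic* media. We are not aware of a rigorous count of these eigenvalues on bounded three-dimensional domains.

In this paper, we show that the answer is negative, and we identify the quantity that does count the eigenvalues. We consider second-order elliptic systems with a single surface band on large dilations $R\Omega$ of a smooth domain. Theorem 3.5 shows that there are no eigenvalues if $\partial\Omega$ is a sphere, and that the resolvent has norm of order $R$ in a suitable weighted space. Theorem 3.6 gives a Weyl law for general genus. Its density is obtained from the half-space prediction by replacing a certain one-form with its harmonic part. Theorem 3.7 verifies the hypotheses on open sets of media with winding number $\pm1$. It also exhibits a medium that has no eigenvalues near the origin on large balls but has of the order of $R^2$ such eigenvalues on large solid tori. Our results concern continuum models and smooth boundaries. We make no claim about the polyhedral lattice samples used in most numerical studies.

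Several of our tools have precedents. Exponential weights that depend on the spectral parameter give resolvent bounds on large intervals [16] and large disks [4], and linear weights underlie the description of bulk spectra in [19]. Our weights are in general nonlinear and solve an eikonal equation of Cauchy–Riemann type. Melin and Sjöstrand [10] used such an equation on a torus to obtain Bohr–Sommerfeld rules for non-self-adjoint operators in two dimensions. The removal of a potential from a Cauchy–Riemann operator by a complex gauge transformation is familiar from [1], and the relation between its determinant and theta functions from [15]. A self-adjoint reduction to a Dirac operator on the boundary appears in [11]. For bordered operators we refer to [18].

Section 2 collects the facts about Cauchy–Riemann operators that explain the phenomenon. We state our results in Section 3 and prove the general theorems in Section 4. Section 5 treats the examples.

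## 2. Review: Cauchy–Riemann operators on closed surfaces

The simplest surface band is $\lambda=\xi_1+i\xi_2$, which is the symbol of a Cauchy–Riemann operator. On a closed surface of diameter $1/h$, the corresponding model problem is $(h\bar\partial-i\lambda\gamma)a=0$, where $\gamma$ is a $(0,1)$-form. If $\gamma=\bar\partial\phi$, conjugation by $e^{i\lambda\phi/h}$ removes $\lambda$ from the equation. Only the part of $\gamma$ that is not $\bar\partial$-exact can therefore produce isolated eigenvalues. We now make this precise.

Let $\Sigma$ be a closed connected Riemann surface of genus $g$, and let $V\cong\mathbb C^g$ be its space of antiholomorphic one-forms. Each $(0,1)$-form has the Hodge decomposition $\gamma=\bar\partial\phi+\gamma_H$ with $\gamma_H\in V$. This decomposition is orthogonal for the norm $\|\gamma\|^2=\int_\Sigma i\bar\gamma\wedge\gamma$.

Fix a space $\mathcal H$ of smooth closed real one-forms that contains exactly one representative of each class in $H^1(\Sigma,\mathbb R)$. By Hodge theory and Schauder estimates, the map
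$$
C^{m+1,1/2}(\Sigma,\mathbb C)/\mathbb C\times\mathcal H\longrightarrow C^{m,1/2}(\Sigma,\Lambda^{0,1}),\qquad(\phi,\vartheta)\longmapsto(d\phi+\vartheta)^{0,1}\tag{2.1}
$$
is a real-linear isomorphism for each $m\ge0$. Let $\mathcal H_0\subset\mathcal H$ be a compact fundamental domain for the lattice of forms with periods in $2\pi\mathbb Z$.

A *Cauchy–Riemann operator* on a smooth complex line bundle $\mathcal K$ is a first-order operator $\bar\partial_{\mathcal K}$ with values in $\Lambda^{0,1}\otimes\mathcal K$ that satisfies $\bar\partial_{\mathcal K}(\phi a)=\phi\,\bar\partial_{\mathcal K}a+\bar\partial\phi\otimes a$. It is Fredholm from $H^1$ to $L^2$, and its index is $\deg\mathcal K+1-g$ by the Riemann–Roch theorem. Two such operators differ by a $(0,1)$-form. By (2.1), each of them is therefore conjugate, via a nowhere vanishing function, to $\bar\partial_{\mathcal K}+i\vartheta^{0,1}$ for some $\vartheta\in\mathcal H_0$.

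Let $G(z)$ be a holomorphic Fredholm family that is invertible for some $z$. The points where it is not invertible are its *characteristic values*. Their multiplicity is the order of vanishing of the determinant of a Lyapunov–Schmidt reduction. By [9], the total multiplicity inside a contour is $\operatorname{tr}\frac1{2\pi i}\oint G^{-1}G'\,dz$.

**Definition 2.1 (Transverse forms).** A smooth $(0,1)$-form $\gamma$ is *transverse* if, for each Cauchy–Riemann operator $\bar\partial_{\mathcal K}$ of index zero, the operator $\bar\partial_{\mathcal K}-iz\gamma$ is invertible for some $z\in\mathbb C$.

Let $\Lambda\subset V$ be the lattice of forms $i\vartheta^{0,1}$ with $\vartheta$ real, harmonic, and with periods in $2\pi\mathbb Z$, so that $V/\Lambda$ is the Jacobian of $\Sigma$. Fix $0\le\varphi\in C_c^\infty(\mathbb C)$ with $\int\varphi=1$, and set $\varphi_T(z)=T^{-2}\varphi(z/T)$.

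**Proposition 2.2.** *Let $\bar\partial_{\mathcal K}$ have index zero.*

1. *If $g=0$, then $\bar\partial_{\mathcal K}$ is invertible.*
2. *If $g\ge1$ and $\gamma_H$ is not tangent to a proper complex subtorus of $V/\Lambda$, then $\gamma$ is transverse. For $g=1$, this condition reads $\gamma_H\neq0$.*
3. *If $\gamma$ is transverse, the characteristic values $z_j$ of $\bar\partial_{\mathcal K}-iz\gamma$ satisfy*
$$
\Big|\sum_j\varphi_T(z_j)-\frac{\|\gamma_H\|^2}{2\pi^2}\Big|\le\frac C{T^2},\qquad T\ge1,
$$
*where $C$ does not depend on $T$ or on $\bar\partial_{\mathcal K}$.*

*Proof.* If $g=0$, then $\deg\mathcal K=-1$, so there are no nonzero holomorphic sections. This proves (1), and also (3) in this case.

Let $g\ge1$, and fix a reference operator $\bar\partial_*$ of degree $g-1$. Conjugating by $e^{\phi_0+z\phi_1}$ for suitable functions $\phi_0,\phi_1$, we may assume that the family is $\bar\partial_*+\beta-iz\gamma_H$ with $\beta\in V$.

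We use Riemann's theorem on the theta divisor and his singularity theorem [2, Chapter 11]. They give an entire function $\theta$ on $V$ that vanishes at $\beta$ to order $\dim\ker(\bar\partial_*+\beta)$. This order equals one on a dense subset of the zero set, and
$$
\Theta(\beta):=|\theta(\beta)|\,e^{-\|\beta\|^2/4\pi}
$$
is $\Lambda$-periodic. The exponent is $-\frac\pi2H(\beta,\beta)$, where $H(\beta,\beta)=\|\beta\|^2/2\pi^2$ is the Hermitian form whose imaginary part is the intersection form on $\Lambda$.

The local Lyapunov–Schmidt determinants of $\beta\mapsto\bar\partial_*+\beta$ have the same zeros as $\theta$. Suppose that the kernel at $\beta$ is spanned by a single section $a$. The dual of the cokernel is then spanned by a holomorphic section $b$ of $\Lambda^{1,0}\otimes\mathcal K^*$. The derivative of the determinant is a nonzero multiple of $\dot\beta\mapsto\int ab\wedge\dot\beta$, which does not vanish because $ab$ is a nonzero holomorphic one-form. Hence the determinants and $\theta$ define the same divisor. The $z_j$ are therefore the zeros of $\theta(\beta-iz\gamma_H)$, with multiplicity.

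If this function vanishes identically, a translate of the Zariski closure of the subgroup $\mathbb C\gamma_H$ of $V/\Lambda$ lies in the theta divisor. That closure is then a proper complex subtorus, which proves (2).

If $\gamma$ is transverse, the functions $z\mapsto\theta(\beta-iz\gamma_H)$, with $\beta$ in a compact fundamental domain, form a compact family of entire functions that does not contain zero. By periodicity, the integral of $|\log\Theta(\beta-iz\gamma_H)|$ over any unit disk is thus bounded independently of $\beta$ and of the disk. Finally,
$$
\sum_j\varphi_T(z_j)=\frac1{2\pi}\int\Delta\varphi_T\,\log|\theta|=\frac{\|\gamma_H\|^2}{2\pi^2}+\frac1{2\pi}\int\Delta\varphi_T\,\log\Theta .
$$
The last term is $O(T^{-2})$, since $\Delta\varphi_T=O(T^{-4})$ is supported in $O(T^2)$ unit disks. ∎

## 3. Main results

We begin with the hypotheses on the medium. Throughout, $D=-i\nabla$.

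**Definition 3.1 (Elliptic symbols).** We denote by $\mathcal P$ the set of polynomials $P(\xi)=\sum_{|\alpha|\le2}C_\alpha\xi^\alpha$ on $\mathbb R^3$, with $C_\alpha\in\mathbb C^{N\times N}$, that have the following property. There is a constant matrix $M$ such that $M\sum_{|\alpha|=2}C_\alpha\xi^\alpha$ has positive definite Hermitian part for all real $\xi\ne0$.

The set $\mathcal P$ is open. It is also closed under taking adjoints, with $M^{-1}$ in place of $M$.

**Definition 3.2 (Point gaps and surface waves).** We say that $\lambda$ lies in a *point gap* of $P$ if $P(\xi)-\lambda$ is invertible for all $\xi\in\mathbb R^3$. Near infinity, the linear homotopy deforms $M(P(\xi)-\lambda)$ to the identity. The class of the resulting map in $\pi_3(GL_N(\mathbb C))$, which is $\mathbb Z$ for $N\ge2$, is the *winding number*. A *surface wave* with unit normal $\nu$ is a nontrivial solution $e^{i\xi\cdot X}v(\nu\cdot X)$ of $P(D)u=\lambda u$ on $\{\nu\cdot X>0\}$ with real $\xi\perp\nu$, $v(0)=0$, and $v\in H^2(\mathbb R^+)$.

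Let $\Omega\subset\mathbb R^3$ be a bounded domain whose boundary $\Sigma$ is smooth, connected, and of genus $g$. We write $\nu(x)$ for the inner unit normal and identify tangent vectors with one-forms. We study
$$
\mathcal L_R:=P(D)\quad\text{on }L^2(R\Omega,\mathbb C^N)\text{ with domain }H^2\cap H_0^1 .
$$
By Gårding's inequality and elliptic regularity, $\mathcal L_R-\lambda$ is Fredholm of index zero for every $\lambda$.

Given a real one-form $k$ on $\Sigma$ and $\psi\in C^\infty(\overline\Omega,\mathbb R)$, we define the half-line operators
$$
B_x(\xi):=P\big(k(x)+i\nabla\psi(x)+\xi+\nu(x)D_t\big)-\lambda,\qquad x\in\Sigma,\quad\xi\in T_x\Sigma,
$$
on $L^2(\mathbb R^+,\mathbb C^N)$ with domain $H^2\cap H^1_0$. Set $\mathcal K_x=\ker B_x(0)$ and $\mathcal K'_x=\ker B_x(0)^*$, and let $\Pi_x,\Pi'_x$ be the orthogonal projections onto these spaces.

**Definition 3.3 (Admissible pairs).** A pair $p=(P,\lambda)\in\mathcal P\times\mathbb C$ is *admissible* for $\Omega$ if there are a smooth closed real one-form $k$ and a function $\psi\in C^\infty(\overline\Omega,\mathbb R)$ such that:

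1. $P(\xi+i\nabla\psi(X))-\lambda$ is invertible for all $X\in\overline\Omega$ and $\xi\in\mathbb R^3$.
2. $B_x(\xi)$ is invertible for all $x\in\Sigma$ and $\xi\ne0$.
3. For each $x$, the spaces $\mathcal K_x$ and $\mathcal K'_x$ are one-dimensional, and the real-linear map
$$
\ell_x:T_x\Sigma\to\operatorname{Hom}(\mathcal K_x,\mathcal K'_x),\qquad\ell_x(\xi)=\Pi'_x\,B_x'(0)[\xi]\big|_{\mathcal K_x}
$$
is invertible.

For $k=0$ and $\psi=0$, these conditions say that $\lambda$ lies in a point gap and that each half-space carries exactly one surface wave, which is nondegenerate and has wave number zero. The weight $\psi$ is what makes the conditions open.

**Proposition 3.4.** *If $p_*$ is admissible with data $(k_*,\psi_*)$, then every $p$ near $p_*$ is admissible, with data $(k,\psi)$ that depend smoothly on $p$ and equal $(k_*,\psi_*)$ at $p_*$.*

Our first theorem excludes eigenvalues when the boundary is a sphere. We write $\psi_R(X)=R\psi(X/R)$, with $\psi$ from Proposition 3.4.

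**Theorem 3.5.** *Assume that $g=0$ and that $p_*$ is admissible. There are a neighborhood $\mathcal N$ of $p_*$ in $\mathcal P\times\mathbb C$ and constants $C_*,R_*>0$ such that, for all $(P,\lambda)\in\mathcal N$ and $R\ge R_*$, we have $\lambda\notin\operatorname{spec}\mathcal L_R$ and*
$$
\frac R{C_*}\le\big\|e^{\psi_R}(\mathcal L_R-\lambda)^{-1}e^{-\psi_R}\big\|_{L^2(R\Omega)}\le C_*R .
$$

Potentials commute with the weight. Hence $\lambda$ also stays in the resolvent set if we add any matrix-valued potential of supremum norm less than $1/(C_*R)$.

Next, let $g$ be arbitrary. By Definition 3.3(3), the kernel of the complexification of $\ell_x$ is a complex line that contains no nonzero real vector. We declare it to be $\Lambda^{1,0}_x$. This makes $\Sigma$ a Riemann surface, and $\ell$ identifies $\Lambda^{0,1}$ with $\operatorname{Hom}(\mathcal K,\mathcal K')$. We define
$$
\kappa:=\Pi'|_{\mathcal K},\qquad\gamma:=\ell^{-1}\kappa\in C^\infty(\Sigma,\Lambda^{0,1}),\qquad\rho:=\frac{\|\gamma_H\|^2}{2\pi^2}.\tag{3.1}
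$$
These objects, and the complex structure, depend on $p$.

**Theorem 3.6.** *Assume that $(P,\lambda_*)$ is admissible and that the associated form $\gamma$ is transverse. There is an open disk $U$ around $\lambda_*$ such that the eigenvalues $\lambda_j$ of $\mathcal L_R$, counted with algebraic multiplicity, satisfy*
$$
\lim_{R\to\infty}\frac1{R^2}\sum_jF(\lambda_j)=\int_UF(\lambda)\rho(\lambda)\,d^2\lambda\qquad\text{for all }F\in C_c(U).\tag{3.2}
$$
*Moreover,*
$$
\rho=\frac1{4\pi^2}\Big|\int_\Sigma\frac{\partial k}{\partial\operatorname{Re}\lambda}\wedge\frac{\partial k}{\partial\operatorname{Im}\lambda}\Big|.\tag{3.3}
$$

For comparison, suppose that $k=0$ and $\psi=0$ at $\lambda_*$. The half-space band at $x$ is then $\xi^{0,1}=(\lambda-\lambda_*)\gamma(x)$ to first order. The usual heuristic of one eigenvalue per phase-space volume $(2\pi)^2$ predicts the density $\rho_{\rm loc}=\|\gamma\|^2/2\pi^2$ at $\lambda_*$. Theorem 3.6 replaces $\gamma$ by $\gamma_H$.

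Finally, we turn to examples. With $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ the Pauli matrices, let
$$
\begin{aligned}
P_{\rm iso}(\xi)&=(\sigma\cdot\xi+i)^2=|\xi|^2-1+2i\,\sigma\cdot\xi,\\
P_{\rm eti}(\xi)&=\tfrac12\sigma_3\big(P_{\rm iso}(\xi)-1\big)=\xi_2\sigma_1-\xi_1\sigma_2+\big(\tfrac12|\xi|^2-1\big)\sigma_3+i\xi_3 .
\end{aligned}
$$
Up to permuting and reflecting the axes, $P_{\rm eti}$ is the second-order Taylor polynomial of the two-band exceptional topological insulator [12, Eq. (1)]. Set $\mathcal G=\{\lambda:|\operatorname{Im}\sqrt\lambda|<1\}$.

**Theorem 3.7.**

1. *Assume that $g=0$. Let $P_*=P_{\rm eti}$ and $K=\{0\}$, or let $P_*=P_{\rm iso}$ and $K\subset\mathcal G$ be compact. There are open neighborhoods $\mathcal U\subset\mathcal P$ of $P_*$ and $U\subset\mathbb C$ of $K$, and a number $R_*$, such that for all $P\in\mathcal U$ and $\lambda\in U$:*
   - *$\lambda$ lies in a point gap of $P$ with winding number $\pm1$;*
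   - *there is a surface wave with eigenvalue $\lambda$ for every unit normal;*
   - *$\lambda\notin\operatorname{spec}\mathcal L_R$ for all $R\ge R_*$.*
2. *There is a smooth solid torus $\Omega$ such that, for $P=P_{\rm iso}+\epsilon\xi_3^2\sigma_3$ and every sufficiently small real $\epsilon\ne0$, the Weyl law (3.2) holds near $\lambda=0$ with $\rho>0$.*

## 4. Proof of main results

We prove Proposition 3.4 in §4.1 and reduce $\mathcal L_R$ to a Cauchy–Riemann operator in §4.2–4.4. Theorems 3.5 and 3.6 follow in §4.5 and §4.6.

### 4.1. Continuation of the weight

Definition 3.3(1) makes the differential equation $B_x(\xi)u=0$ hyperbolic, so $B_x(\xi)$ is Fredholm. Set $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\|u\|_\xi=\sum_{j\le2}\langle\xi\rangle^{2-j}\|D_t^ju\|$. Gårding's inequality for $MB_x(\xi)$, together with the equation itself, gives
$$
\|u\|_\xi\le C\|B_x(\xi)u\|\tag{4.1}
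$$
for large $|\xi|$, locally uniformly in all data. For an admissible pair, Definition 3.3(2) and compactness extend (4.1) to $|\xi|\ge\epsilon$ for each $\epsilon>0$.

*Proof of Proposition 3.4.* For small $\eta\in T_x\Sigma\otimes\mathbb C$ and $p$ near $p_*$, consider
$$
B(x,\eta,p)=P\big(k_*(x)+i\nabla\psi_*(x)+\eta+\nu(x)D_t\big)-\lambda .
$$
Split the domain and the target into the lines $\mathcal K_x,\mathcal K'_x$ belonging to $p_*$ and their orthogonal complements. The block between the complements is invertible. Its Schur complement $q(x,\eta,p)$ takes values in $\operatorname{Hom}(\mathcal K_x,\mathcal K'_x)\cong\Lambda_x^{0,1}$. It is smooth in $x$, holomorphic in $(\eta,p)$, and satisfies
$$
q(x,\eta,p_*)=\eta^{0,1}+O(|\eta|^2).\tag{4.2}
$$
The operator $B(x,\eta,p)$ is invertible if $q\neq0$. If $q=0$, its kernel and that of its adjoint are spanned by single functions $v$ and $v'$. The differential of $q$ in $(\eta,p)$ is then a nonzero multiple of $\langle(dB)v,v'\rangle$.

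We solve the eikonal equation
$$
q(x,\eta(x),p)=0\quad\text{on }\Sigma,\qquad\eta=d\phi+\vartheta,\tag{4.3}
$$
for $\vartheta\in\mathcal H$ and a complex function $\phi\in C^{2,1/2}$ of mean zero. By (4.2), the linearization at $(\phi,\vartheta,p)=(0,0,p_*)$ is the isomorphism (2.1). The implicit function theorem therefore gives a locally unique solution for $p$ near $p_*$.

Equation (4.3) is elliptic, so $\phi$ is smooth. Elliptic regularity also shows that the linearization at each of these solutions is an isomorphism in the spaces of (2.1) for every $m\ge1$. By the implicit function theorem in those spaces and uniqueness, $(\phi,\vartheta)$ depends smoothly on $p$ in every $C^m$.

Write points near $\Sigma$ as $X=x+s\nu(x)$ with $0\le s<s_0$. Choose a cutoff $\chi\in C_c^\infty([0,s_0),[0,1])$ that equals one on $[0,s_0/2]$, and set
$$
k=k_*+\operatorname{Re}\eta,\qquad\psi=\psi_*+\chi(s)\operatorname{Im}\phi(x).
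$$
Then $k$ is closed, and $k+i\nabla\psi=k_*+i\nabla\psi_*+\eta$ on $\Sigma$.

Condition (1) of Definition 3.3 persists by ellipticity and compactness. On a fixed small ball of real vectors $\xi$, the map $\xi\mapsto q(x,\eta(x)+\xi,p)$ vanishes at zero and is $C^1$-close to the isomorphism $\xi\mapsto\xi^{0,1}$. This gives condition (3), and condition (2) on that ball. Outside the ball, condition (2) persists by (4.1). ∎

Differentiating (4.3) in a direction $(\dot P,\dot\lambda)$, we obtain at each $p$ the identity
$$
\ell_x(\dot\eta)+\Pi'_x\,\dot P(k+i\nabla\psi+\nu D_t)\big|_{\mathcal K_x}=\dot\lambda\,\kappa_x .\tag{4.4}
$$
Writing $\partial_1,\partial_2$ for the derivatives in $\operatorname{Re}\lambda$ and $\operatorname{Im}\lambda$, we have in particular
$$
(\partial_1\eta)^{0,1}=\gamma,\qquad(\partial_2\eta)^{0,1}=i\gamma .\tag{4.5}
$$
The forms $\partial_j\eta$ and $\partial_jk$ are cohomologous. Hence the harmonic representatives of $\partial_1k$ and $\partial_2k$ are $2\operatorname{Re}\gamma_H$ and $2\operatorname{Re}(i\gamma_H)$. Their wedge product is $2i\bar\gamma_H\wedge\gamma_H$. This proves (3.3) and shows that $\rho$ is continuous.

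From now on, $p$ ranges over a compact neighborhood $\mathcal N$ of $p_*$ on which Proposition 3.4 holds. All constants in §4.2–4.5 are uniform in $p\in\mathcal N$. The spaces $\mathcal K_x$ and $\mathcal K'_x$ form line bundles that are smooth in $(x,p)$. By hyperbolicity, their smooth sections decay exponentially in $t$, together with all derivatives.

### 4.2. Boundary-layer coordinates

Set $h=1/R$. After rescaling, $e^{\psi_R}(\mathcal L_R-\lambda)e^{-\psi_R}$ becomes
$$
\mathcal A_h:=P(hD+i\nabla\psi)-\lambda\quad\text{on }L^2(\Omega)\text{ with domain }H^2\cap H_0^1 .
$$
We write $H^m_h$ for the Sobolev norms formed with $hD$. The standard elliptic estimate and interpolation give
$$
\|u\|_{H^2_h}\le C\big(\|\mathcal A_hu\|+\|u\|\big).\tag{4.6}
$$

Choose $\vartheta=\vartheta(h,p)\in\mathcal H_0$ so that $k/h+\vartheta$ has periods in $2\pi\mathbb Z$. Then $E_h=\exp\big(i\int(k/h+\vartheta)\big)$ is a smooth unimodular function on $\Sigma$. Let $m(x,s)\,dx\,ds$ be the volume element of the collar $\{s<s_0\}$, and set
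$$
(U_hu)(x,t)=\big(h\,m(x,ht)\big)^{1/2}\,\overline{E_h(x)}\,u(x+ht\nu(x)).
$$
This maps $L^2$ of the collar isometrically onto the functions in $Y:=L^2(\Sigma\times\mathbb R^+,\mathbb C^N)$ that are supported in $\{ht\le s_0\}$.

In local coordinates $y$ on $\Sigma$, conjugation by $U_h$ turns $hD+i\nabla\psi$ into
$$
\sum_{l=1}^2(\nabla y_l)\,(hD_{y_l}+k_l+h\vartheta_l)+\nu D_t+i\nabla\psi+\tfrac{ih}2\nabla\log m .
$$
Consequently,
$$
\widetilde{\mathcal A}_h:=U_h\mathcal A_hU_h^{-1}=\sum_{|\alpha|+j\le2}c_{\alpha j}(y,ht,h)\,(hD_y)^\alpha D_t^j,\qquad\sum_{\alpha,j}c_{\alpha j}(y,0,0)\,\xi^\alpha D_t^j=B_y(\xi).\tag{4.7}
$$
The coefficients $c_{\alpha j}(y,s,h)$ are smooth, also in $(p,\vartheta)$, and this differential expression makes sense for every $\vartheta\in\mathcal H$.

We regard sections of $\mathcal K$ and $\mathcal K'$ as elements of $Y$, and we write $\chi_h(t)=\chi(ht)$. Let $a$ be a smooth section of $\mathcal K$. Since $B_x(0)a=0$ and $a$ decays exponentially, Taylor expansion of (4.7) gives
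$$
\widetilde{\mathcal A}_h(\chi_ha)=h\,\chi_h\mathcal Ma+O(h^2)\quad\text{in }Y,\tag{4.8}
$$
where
$$
\mathcal M=\sum_{|\alpha|=1,\ j}c_{\alpha j}(y,0,0)D_y^\alpha D_t^j+\sum_j\big(t\,\partial_sc_{0j}+\partial_hc_{0j}\big)(y,0,0)\,D_t^j .
$$
We define the *surface operator* $\mathcal D=\mathcal D_{p,\vartheta}:=\Pi'\mathcal M$, which maps sections of $\mathcal K$ to sections of $\mathcal K'$. By (4.7) and the preceding formula for $hD+i\nabla\psi$, it satisfies
$$
\mathcal D(\phi a)=\phi\,\mathcal Da-i\ell(d\phi)a,\qquad\mathcal D_{p,\vartheta}=\mathcal D_{p,0}+\ell(\vartheta)
$$
for scalar functions $\phi$. Thus $\bar\partial_{\mathcal K}:=i\ell^{-1}\mathcal D_{p,0}$ is a Cauchy–Riemann operator, and
$$
i\ell^{-1}(\mathcal D_{p,\vartheta}-z\kappa)=\bar\partial_{\mathcal K}+i\vartheta^{0,1}-iz\gamma .\tag{4.9}
$$

The adjoint $\mathcal A_h^*$ arises in the same way from the pair $(P^*,\bar\lambda)$. This pair is admissible with data $(k,-\psi)$ and with the roles of $\mathcal K$ and $\mathcal K'$ exchanged. Let $\mathcal M'$ be its operator in (4.8). For a smooth section $b$ of $\mathcal K'$, we have $\langle\widetilde{\mathcal A}_h\chi_ha,\chi_hb\rangle=\langle\chi_ha,\widetilde{\mathcal A}_h^*\chi_hb\rangle$. Dividing by $h$ and letting $h\to0$ shows that $\Pi\mathcal M'=\mathcal D^*$.

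Finally, we define $J_h,J'_h:Y\to L^2(\Omega)$ by
$$
J_h=U_h^{-1}\chi_h\Pi,\qquad J'_h=U_h^{-1}\chi_h\Pi' .
$$
Up to errors of norm $O(e^{-c/h})$, we have
$$
J_h^*J_h=\Pi,\qquad J_h'^*J'_h=\Pi',\qquad J_h'^*J_h=\Pi'\Pi .\tag{4.10}
$$

### 4.3. Interior and boundary-layer estimates

The next lemma shows that approximate null vectors of $\mathcal A_h$ are surface waves with slowly varying amplitude.

**Lemma 4.1.** *For all small $h$ and all $u\in H^2\cap H_0^1(\Omega)$,*
$$
[u]:=\|u-J_hJ_h^*u\|+h\|J_h^*u\|_{H^1(\Sigma,\mathcal K)}\le C\big(\|\mathcal A_hu\|+h\|u\|\big).
$$

*Proof.* The left-hand side is a seminorm with $[u]\le C\|u\|_{H_h^1}$. The commutator of $\mathcal A_h$ with a smooth cutoff, applied to $u$, has norm at most $Ch\|u\|_{H_h^1}$. By (4.6) and a partition of unity, it therefore suffices to treat functions supported in a small, $h$-independent neighborhood of a given point of $\overline\Omega$.

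*Interior region.* Near an interior point $X_0$, Plancherel's theorem and Definition 3.3(1) give
$$
\|u\|_{H_h^2}\le C\big\|\big(P(hD+i\nabla\psi(X_0))-\lambda\big)u\big\|.
$$
The difference between this frozen operator and $\mathcal A_h$ can be absorbed if the neighborhood and $h$ are small. Hence $[u]\le C\|\mathcal A_hu\|$.

*Frozen boundary problem.* Fix a boundary point, with coordinate $y=0$. Write $B(\xi)=B_0(\xi)$, and let $v_0\in\mathcal K_0$ and $v'_0\in\mathcal K'_0$ be unit vectors. We claim that
$$
|\xi|\langle\xi\rangle|A|+\|w\|_\xi\le C\Big(\|B(\xi)(Av_0+w)\|+\langle\xi\rangle^2|\langle w,v_0\rangle|\Big)\tag{4.11}
$$
for all $\xi\in\mathbb R^2$, $A\in\mathbb C$, and $w\in H^2\cap H_0^1(\mathbb R^+)$.

Moving the $v_0$-component of $w$ into $A$, we may assume that $w\perp v_0$. For $|\xi|\ge\epsilon$, the claim then follows from (4.1). For small $\xi$, we have
$$
f:=B(\xi)(Av_0+w)=B(0)w+A\,B'(0)[\xi]v_0+O\big(|\xi|\,\|w\|_{H^2}+|\xi|^2|A|\big).
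$$
Pairing with $v'_0$ and using Definition 3.3(3) gives
$$
|\xi||A|\le C\big(\|f\|+|\xi|\,\|w\|_{H^2}+|\xi|^2|A|\big).
$$
Since $B(0)$ is bounded below on the complement of $v_0$, we also have
$$
\|w\|_{H^2}\le C\big(\|f\|+|\xi||A|+|\xi|\,\|w\|_{H^2}\big).
$$
These two inequalities imply (4.11) for $|\xi|\le\epsilon$ if $\epsilon$ is small.

*Boundary-layer region.* Suppose that $\tilde u=U_hu$ is supported in $\{|y|<\delta,\ ht<\delta\}$ with $\delta<s_0/2$. Let $v(y,t)$ be a smooth local unit section of $\mathcal K$ with $v(0,\cdot)=v_0$. Write
$$
\tilde u=A(y)v+w,\qquad w(y,\cdot)\perp v(y,\cdot),
$$
so that $J_h^*u=Av$. Set
$$
\mathcal E=\sum_{1\le|\alpha|\le2}\|(hD_y)^\alpha A\|+\sum_{|\alpha|+j\le2}\|(hD_y)^\alpha D_t^jw\| .
$$
Since $U_h(u-J_hJ_h^*u)=w+(1-\chi_h)Av$, we have $[u]\le C(\mathcal E+h\|u\|)$.

We apply (4.11) after a Fourier transform in $y$. The identity $\langle w,v_0\rangle=\langle w,v_0-v\rangle$ bounds the last term, and we obtain
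$$
\mathcal E\le C\|B(hD_y)(Av_0+w)\|+C(\delta+h)\mathcal E .\tag{4.12}
$$

Let $\widehat{\mathcal A}$ be the operator (4.7) with $ht$ replaced by $\hat s=\min\{ht,\delta\}$ in its coefficients, so that $\widehat{\mathcal A}\tilde u=\widetilde{\mathcal A}_h\tilde u$. Its coefficients differ from those of $B(hD_y)$ by $O(\delta+h)$, and therefore
$$
\|(\widehat{\mathcal A}-B(hD_y))w\|\le C(\delta+h)\mathcal E .
$$
The difference $\widehat{\mathcal A}(Av)-B(hD_y)(Av_0)$ consists of three kinds of terms.

- Terms in which some $hD_y$ falls on $v$ are bounded by $Ch(\|u\|+\mathcal E)$.
- Terms with $|\alpha|\ge1$ in which every $hD_y$ falls on $A$ are bounded by $C(\delta+h)\mathcal E$.
- Since $B_y(0)v=0$ and $B(0)v_0=0$, the terms with $\alpha=0$ add up to
$$
A\sum_j\big(c_{0j}(y,\hat s,h)-c_{0j}(y,0,0)\big)D_t^jv .
$$
The differences of coefficients are $O(h(1+t))$ and $v$ decays exponentially, so this sum is bounded by $Ch\|u\|$.

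Substituting into (4.12), we find $\mathcal E\le C(\|\mathcal A_hu\|+h\|u\|)+C(\delta+h)\mathcal E$, with $C$ independent of $\delta$. The last term can be absorbed when $\delta$ and $h$ are small. ∎

### 4.4. Reduction to the surface operator

In this subsection, we consider sequences with
$$
h_n\to0,\qquad p_n\to p\ \text{ in }\mathcal N,\qquad\vartheta(h_n,p_n)\to\vartheta .\tag{4.13}
$$
Every sequence $(h_n,p_n)$ with $h_n\to0$ has a subsequence of this kind. We write $\mathcal A_n,J_n,J'_n$ for the operators belonging to $(h_n,p_n)$. The symbols $\mathcal K,\mathcal K',\Pi,\Pi',\kappa$, and $\mathcal D$ refer to the limit $(p,\vartheta)$.

**Lemma 4.2 (Compactness).** *Assume that $u_n\in H^2\cap H_0^1(\Omega)$, that $z_n\to z$, and that $u_n$ and $f_n=(h_n^{-1}\mathcal A_n-z_n)u_n$ are bounded in $L^2$. Then there is an $a\in H^1(\Sigma,\mathcal K)$ such that, along a subsequence,*
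$$
\|u_n-J_na\|\to0,\qquad\|u_n\|\to\|a\|,\qquad J_n'^*f_n\rightharpoonup(\mathcal D-z\kappa)a .
$$

*Proof.* By Lemma 4.1, the sections $J_n^*u_n$ are bounded in $H^1$, and $u_n-J_nJ_n^*u_n\to0$. Rellich's theorem, applied in local frames, gives a subsequence along which $J_n^*u_n$ converges in $Y$ to some $a\in H^1(\Sigma,\mathcal K)$. Together with (4.10), this proves the first two statements and shows that $J_n'^*u_n\to\kappa a$.

Let $b$ be a smooth section of $\mathcal K'$. Its projections onto the bundles belonging to $p_n$ converge to $b$ in $C^\infty$. The expansion (4.8) for the adjoint therefore gives
$$
\langle h_n^{-1}\mathcal A_nu_n,J'_nb\rangle=\langle u_n,h_n^{-1}\mathcal A_n^*J'_nb\rangle\longrightarrow\langle a,\mathcal M'b\rangle=\langle\mathcal Da,b\rangle .
$$
Every weak limit of the bounded sequence $J_n'^*f_n$ is a section of $\mathcal K'$, so the last statement follows. ∎

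**Lemma 4.3.** *The operator $\mathcal D_{p,\vartheta}:H^1(\Sigma,\mathcal K)\to L^2(\Sigma,\mathcal K')$ has index zero.*

*Proof.* The index does not depend on $\vartheta$, so we may use any sequence (4.13) with $p_n=p$. Let $a_1,\dots,a_r$ and $b_1,\dots,b_{r'}$ be orthonormal bases of $\ker\mathcal D$ and $\ker\mathcal D^*$. The bordered operator
$$
(u,c)\longmapsto\Big(h_n^{-1}\mathcal A_nu+\sum_{j=1}^{r'}c_jJ'_nb_j,\ \big(\langle u,J_na_i\rangle\big)_{i=1}^r\Big)
$$
has index $r'-r$.

Suppose that it has null vectors $(u_n,c_n)$ with $\|u_n\|+|c_n|=1$ for infinitely many $n$. Lemma 4.2 then gives a pair $(a,c)$ with
$$
\|a\|+|c|=1,\qquad\mathcal Da+\sum_jc_jb_j=0,\qquad a\perp\ker\mathcal D .
$$
The $b_j$ are orthogonal to the range of $\mathcal D$, so $c=0$ and then $a=0$, a contradiction. The bordered operator is thus injective for large $n$, and $r'\le r$. The same argument for $\mathcal A_n^*$ gives $r\le r'$. ∎

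**Proposition 4.4.** *Let $G(z)=\mathcal D-z\kappa$.*

1. *If $G(z)$ is invertible for all $z$ in a compact set $Z$, then so is $h_n^{-1}\mathcal A_n-z$ for large $n$, and*
$$
\sup_{z\in Z}\big\|(h_n^{-1}\mathcal A_n-z)^{-1}-J_nG(z)^{-1}\Pi'J_n'^*\big\|\to0 .
$$
2. *If $G(z)$ is invertible on the boundary of a disk, then, for large $n$, the number of eigenvalues of $h_n^{-1}\mathcal A_n$ in the disk equals the number of characteristic values of $G$ in it. Both are counted with multiplicity.*

*Proof.* Suppose that $\|u_n\|=1$ and $(h_n^{-1}\mathcal A_n-z_n)u_n\to0$ along a subsequence, with $z_n\to z\in Z$. Lemma 4.2 gives $G(z)a=0$ with $\|a\|=1$, which is impossible. Since $\mathcal A_n$ has index zero, the inverses exist for large $n$ and are bounded uniformly on $Z$.

Now let $f_n$ be bounded, let $z_n\to z$ in $Z$, and set $u_n=(h_n^{-1}\mathcal A_n-z_n)^{-1}f_n$. Along a subsequence, $u_n-J_na\to0$ and $J_n'^*f_n\rightharpoonup G(z)a$. The operator $G(z)^{-1}$ is compact on $L^2$, so $G(z_n)^{-1}\Pi'J_n'^*f_n\to a$ in norm. This applies to every subsequence and every choice of $f_n$ and $z_n$, which proves (1).

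For (2), let $Q_n$ be the Riesz projection of $h_n^{-1}\mathcal A_n$ for the disk, and set
$$
S=-\frac1{2\pi i}\oint G(z)^{-1}\Pi'\,dz .
$$
By the analytic Fredholm theorem, $S$ has finite rank. By (1), $\|Q_n-J_nSJ_n'^*\|\to0$. For large $n$, the operator $J_nSJ_n'^*$ is thus injective on the range of $Q_n$, so $\operatorname{rank}Q_n\le\operatorname{rank}S$. The difference $Q_n-J_nSJ_n'^*$ then has bounded rank, and its trace tends to zero. Using (4.10), we obtain
$$
\operatorname{rank}Q_n=\operatorname{tr}(SJ_n'^*J_n)+o(1)\longrightarrow\operatorname{tr}(S\kappa)=\operatorname{tr}\frac1{2\pi i}\oint G(z)^{-1}G'(z)\,dz .
$$
Both sides are integers, and (2) follows. ∎

### 4.5. Proof of Theorem 3.5

If $g=0$, then $\mathcal H=\{0\}$. By (4.9), Lemma 4.3, and Proposition 2.2(1), the operator $\mathcal D_{p,0}$ is invertible for every $p\in\mathcal N$.

Proposition 4.4(1) with $Z=\{0\}$ shows that, along every sequence (4.13), $\mathcal A_n$ is eventually invertible and $h_n\mathcal A_n^{-1}$ is bounded. By compactness of $\mathcal N$, we have $\|\mathcal A_h^{-1}\|\le C/h$ for all $p\in\mathcal N$ and all small $h$.

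For the lower bound, take a nonzero smooth section $a$ of $\mathcal K$ that depends smoothly on $p$. Then $\|J_ha\|\ge c$ by (4.10), and $\|\mathcal A_hJ_ha\|\le Ch$ by (4.8). ∎

### 4.6. Proof of Theorem 3.6

We first show that transversality persists for $\lambda$ near $\lambda_*$. Otherwise, (4.9) gives $\lambda_n\to\lambda_*$ and $\vartheta_n\to\vartheta$ in $\mathcal H_0$ such that the corresponding operators $\mathcal D-z\kappa$ are not invertible for any $z$. After identifying nearby bundles by orthogonal projection, these operators converge in $L(H^1,L^2)$. The limit family is then nowhere invertible, contrary to our hypothesis. Choose $U$ so that $\{P\}\times\overline U\subset\mathcal N$ and $\gamma$ is transverse on $\overline U$.

The eigenvalues of $h^{-1}\mathcal A_h$ at $p=(P,\lambda)$ are the numbers $(\lambda_j-\lambda)/h$. Along each sequence (4.13) in $\{P\}\times\overline U$, the characteristic values of the limit family are discrete. By Proposition 4.4, the rescaled eigenvalues converge to them locally, with multiplicity. This has two consequences.

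First, compactness of $\overline U\times\mathcal H_0$ gives
$$
\#\{j:|\lambda_j-\lambda|\le h\}\le C\qquad\text{for all }\lambda\in\overline U\text{ and all small }h.\tag{4.14}
$$
Second, set $n_{h,T}(\lambda)=\sum_j\varphi_T\big((\lambda_j-\lambda)/h\big)$. The constant in Proposition 2.2(3) does not depend on $\vartheta$, so for each fixed $\lambda\in U$ and $T\ge1$,
$$
\limsup_{h\to0}|n_{h,T}(\lambda)-\rho(\lambda)|\le C(\lambda)\,T^{-2}.\tag{4.15}
$$

Let $F\in C_c(U)$. By (4.14), $n_{h,T}$ is bounded on the support of $F$ by a constant independent of $T$, once $h$ is small depending on $T$. Fatou's lemma, applied first in $h$ and then in $T$, turns (4.15) into
$$
\lim_{T\to\infty}\ \limsup_{h\to0}\Big|\int F\,(n_{h,T}-\rho)\,d^2\lambda\Big|=0 .
$$
On the other hand, for fixed $T$,
$$
\int F\,n_{h,T}\,d^2\lambda=h^2\sum_j\int F(\lambda_j-hz)\varphi_T(z)\,d^2z=h^2\sum_jF(\lambda_j)+o(1).
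$$
Here we used that $F$ is uniformly continuous and that only $O(h^{-2})$ eigenvalues contribute, by (4.14). This proves (3.2). Formula (3.3) was proved in §4.1. ∎

## 5. Application: two-band models

This section contains the proof of Theorem 3.7.

### 5.1. Admissibility

The eigenvalues $(\pm|\xi|+i)^2$ of $P_{\rm iso}(\xi)$ lie on $\partial\mathcal G$, so the connected set $\mathcal G$ is a point gap. The map $\xi\mapsto P_{\rm iso}(\xi)/(1+|\xi|^2)$ is the inverse stereographic projection onto $SU(2)\cong S^3$. The winding number is therefore $\pm1$ throughout $\mathcal G$. Since $1\in\mathcal G$, the same holds for $P_{\rm eti}$ at $\lambda=0$.

**Lemma 5.1.** *For every $\Omega$, the pairs $(P_{\rm iso},\lambda)$ with $\lambda\in\mathcal G$ and the pair $(P_{\rm eti},0)$ are admissible with $k=0$ and $\psi=0$.*

*Proof.* The symbol $P_{\rm iso}$ is invariant under simultaneous rotations of $\xi$ and $\sigma$, so we may take $\nu=e_3$. We factor
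$$
P_{\rm iso}(\xi)-\lambda=(\sigma\cdot\xi+i\mu_1)(\sigma\cdot\xi+i\mu_2),\qquad\mu_{1,2}=1\pm i\sqrt\lambda,\qquad\operatorname{Re}\mu_j>0 .
$$
For $\xi=(\xi_1,\xi_2,0)$, let $r_j=(|\xi|^2+\mu_j^2)^{1/2}$ with $\operatorname{Re}r_j>0$. The decaying solutions of the half-line equation form a two-dimensional space. Hence $B_x(\xi)$ has index zero, and it is invertible exactly when a basis of this space has linearly independent boundary values.

For $\lambda\neq0$, a basis is
$$
e^{-r_jt}\begin{pmatrix}\xi_1-i\xi_2\\-i(r_j+\mu_j)\end{pmatrix},\qquad j=1,2.
$$
We have $r_1+\mu_1\ne r_2+\mu_2$, because equality and $(r_j+\mu_j)(r_j-\mu_j)=|\xi|^2$ would imply $\mu_1=\mu_2$. For $\lambda=0$, we replace the second solution by the $\mu$-derivative of the first, whose boundary value is $(0,-i(1+1/r_1))$. In both cases, the boundary values are independent if and only if $\xi\ne0$.

We return to a general normal $\nu$, and let $\zeta_\pm$ be unit eigenvectors of $\sigma\cdot\nu$ with eigenvalues $\pm1$. Then
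$$
B_x(0)=-\partial_t^2+2(\sigma\cdot\nu)\partial_t-1-\lambda .
$$
The kernels of this operator and of its adjoint are spanned by $v=f\zeta_-$ and $v'=\bar f\zeta_+$, where
$$
f(t)=\frac{e^{-\mu_2t}-e^{-\mu_1t}}{\mu_1-\mu_2}\quad\big(f=te^{-t}\text{ if }\lambda=0\big),\qquad\int_0^\infty f^2\,dt=\frac1{4(1+\lambda)}\ne0 .
$$
For tangent vectors $\xi$,
$$
\langle B_x'(0)[\xi]v,v'\rangle=2i\,\langle(\sigma\cdot\xi)\zeta_-,\zeta_+\rangle\int_0^\infty f^2\,dt .\tag{5.1}
$$
In an oriented orthonormal frame, this is a nonzero multiple of $\xi_1-i\xi_2$, which gives Definition 3.3(3).

Finally, $P_{\rm eti}$ is obtained from $P_{\rm iso}-1$ by multiplication with a constant invertible matrix. This preserves all three conditions. ∎

### 5.2. Domains bounded by a sphere

The absence of eigenvalues in Theorem 3.7(1) follows from Lemma 5.1 and Theorem 3.5 by covering $K$ with finitely many neighborhoods. The point gap and its winding number persist under small perturbations. By (4.2) and the implicit function theorem, $q(x,\cdot,p)$ has a *real* zero for every $x\in\Sigma$ and every $p$ near $p_*$. Since $k_*=0$ and $\psi_*=0$, this zero gives a surface wave with normal $\nu(x)$. Every unit vector occurs as a normal of $\Sigma$, and Theorem 3.7(1) is proved. ∎

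The half-space prediction for $P_{\rm eti}$ is far from zero. At $\lambda=0$, we have $v=f\zeta_-$ and $v'=\sigma_3\bar f\zeta_+$, where $f$ belongs to $(P_{\rm iso},1)$. Then (3.1) gives $\gamma=-i\bar\partial x_3$, so that
$$
\rho_{\rm loc}=\frac1{4\pi^2}\int_\Sigma(1-\nu_3^2).
$$
For the ball of radius $R$, this predicts $2R^2/3\pi$ eigenvalues per unit area at the origin, whereas a fixed disk around the origin contains none.

### 5.3. A solid torus

Consider the triangle with vertices $(r,x_3)=(1,-1),(2,0),(1,1)$ in cylindrical coordinates. We have $\nu_3=0$ on its vertical side and $\nu_3^2=\frac12$ on the other two sides, so $\oint\nu_3^2\,dx_3=\pm1$. Round off the corners so that this integral stays nonzero, and let $\Omega$ be the resulting solid of revolution. The form $\tau=\nu_3^2\,dx_3$ on $\Sigma$ is the pullback of a form on the profile curve. It is real and closed, and it is not exact.

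Let $\eta(\epsilon,\lambda)$ be the solution of (4.3) for $P=P_{\rm iso}+\epsilon\xi_3^2\sigma_3$ near $p_*=(P_{\rm iso},0)$. By Lemma 5.1 and local uniqueness, $\eta(0,\lambda)=0$. By (5.1), the complex structure at $\epsilon=0$ does not depend on $\lambda$.

The equation $-f''=2f'+(1+\lambda)f$ gives $-\int f''f=(1+\lambda)\int f^2$. In addition, only the tangential part $dx_3$ of $e_3$ contributes to $\langle\sigma_3\zeta_-,\zeta_+\rangle$. Hence (4.4) and (5.1) yield
$$
\big(2i\,\partial_\epsilon\eta(0,\lambda)+(1+\lambda)\tau\big)^{0,1}=0 .
$$
Differentiating in $\operatorname{Im}\lambda$, we find that $\partial_\epsilon\partial_2\eta(0,0)+\tau/2$ has vanishing $(0,1)$-part. This form is closed and has real periods, so it vanishes by (2.1). Thus
$$
\partial_2\eta(\epsilon,0)=-\tfrac\epsilon2\,\tau+O(\epsilon^2),
$$
and the real cohomology class of this form is nonzero for small $\epsilon\ne0$.

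By (4.5) and (2.1), now applied to the complex structure belonging to $(P,0)$, we conclude that $\gamma_H\neq0$. Proposition 2.2(2) shows that $\gamma$ is transverse. Theorem 3.6 then gives (3.2), with $\rho>0$ near the origin. This completes the proof of Theorem 3.7. ∎

## References

[1] Y. Aharonov and A. Casher, *Ground state of a spin-1/2 charged particle in a two-dimensional magnetic field*, Phys. Rev. A, 19 (1979), pp. 2461–2462.

[2] C. Birkenhake and H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.

[3] M. M. Denner, A. Skurativska, F. Schindler, M. H. Fischer, R. Thomale, T. Bzdušek, and T. Neupert, *Exceptional topological insulators*, Nat. Commun., 12 (2021), 5681.

[4] S. Dodson, R. Goh, and B. Sandstede, *Efficient numerical computation of spiral spectra with exponentially-weighted preconditioners*, arXiv:2405.05897.

[5] Z. Gong, Y. Ashida, K. Kawabata, K. Takasan, S. Higashikawa, and M. Ueda, *Topological phases of non-Hermitian systems*, Phys. Rev. X, 8 (2018), 031079.

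[6] L. Jezequel, L. Herviou, and J. H. Bardarson, *Why finite-size non-Hermitian eigenvalues can miss asymptotic eigenstates in topological physics*, arXiv:2601.05234.

[7] K. Kawabata, K. Shiozaki, and S. Ryu, *Topological field theory of non-Hermitian systems*, Phys. Rev. Lett., 126 (2021), 216405.

[8] K. Kawabata, K. Shiozaki, M. Ueda, and M. Sato, *Symmetry and topology in non-Hermitian physics*, Phys. Rev. X, 9 (2019), 041015.

[9] I. C. Gohberg and E. I. Sigal, *An operator generalization of the logarithmic residue theorem and the theorem of Rouché*, Math. USSR Sb., 13 (1971), pp. 603–625.

[10] A. Melin and J. Sjöstrand, *Bohr–Sommerfeld quantization condition for non-selfadjoint operators in dimension 2*, Astérisque, 284 (2003), pp. 181–244.

[11] A. Moroianu, T. Ourmières-Bonafos, and K. Pankrashkin, *Dirac operators on hypersurfaces as large mass limits*, Comm. Math. Phys., 374 (2020), pp. 1963–2013.

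[12] D. Nakamura, T. Bessho, and M. Sato, *Bulk-boundary correspondence in point-gap topological phases*, Phys. Rev. Lett., 132 (2024), 136401.

[13] M. Pavliuk, A. Iliasov, E. J. Bergholtz, and T. Bzdušek, *Universal aspects of bulk density of states in non-Hermitian lattices*, arXiv:2608.14508.

[14] E. Prodan and H. Schulz-Baldes, *Bulk and Boundary Invariants for Complex Topological Insulators*, Springer, 2016.

[15] D. Quillen, *Determinants of Cauchy–Riemann operators over a Riemann surface*, Funct. Anal. Appl., 19 (1985), pp. 31–34.

[16] B. Sandstede and A. Scheel, *Absolute and convective instabilities of waves on unbounded and large bounded domains*, Phys. D, 145 (2000), pp. 233–277.

[17] J. Sirker, *Bulk-boundary correspondence in topological two-dimensional non-Hermitian systems: Toeplitz operators and singular values*, arXiv:2602.13916.

[18] J. Sjöstrand and M. Zworski, *Elementary linear algebra for advanced spectral problems*, Ann. Inst. Fourier, 57 (2007), pp. 2095–2141.

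[19] H.-Y. Wang, F. Song, and Z. Wang, *Amoeba formulation of non-Bloch band theory in arbitrary dimensions*, Phys. Rev. X, 14 (2024), 021011.
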